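\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in,letterpaper]{geometry}
\usepackage{amssymb,amsthm,mathrsfs,enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Overturning in a continuously stratified fluid]{Overturning internal waves and gravity currents in a continuously stratified fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solitary waves and bores in a two-dimensional channel of ideal fluid with a continuous, stable density profile and no background shear. In the Boussinesq approximation they solve the Dubreil-Jacotin--Long equation. We show that the form of large waves depends on the buoyancy frequency $N$ at the bed.

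Suppose that $N^2$ has a simple zero at the bed, as it does under a no-flux condition. If the stratified layer has finite thickness, we prove that every monotone wave above a threshold amplitude is overturned, and that the threshold is independent of the depth. In deep channels we construct classical bores and solitary waves that overhang although they have no stagnation point and no closed streamline. The bores persist for the full Euler equations when the density variation is small.

Suppose instead that $N$ is positive at the bed. Then deep channels carry exact gravity currents, that is, bores containing a semi-infinite body of stagnant fluid. The front of every such current meets the bed at $90^\circ$, in contrast with the $60^\circ$ found by von K\'arm\'an for a density jump.

The main tool is an identity that recovers the velocity on the bed from the density field.
\end{abstract}

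\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Internal waves in the ocean can displace the density surfaces by a hundred meters and still travel long distances with little change of form. A basic question about such a wave is whether it can \emph{overturn}, carrying heavy fluid above light fluid while remaining an exact traveling solution.

When the density jumps across a sharp interface, there has been much recent progress on this question. Overhanging surface waves with constant vorticity were constructed for weak gravity by Hur and Wheeler~\cite{hw} and by D\'avila, del Pino, Musso, and Wheeler~\cite{ddmw}. Cadiot and Haziot~\cite{ch} followed a global branch into the overhanging regime with computer assistance. For two fluid layers, Chen, Walsh, and Wheeler~\cite{cww} proved that the slope of the interface becomes unbounded along the curve of elevation bores constructed in~\cite{cwwfronts}. In the Boussinesq limit they obtained an alternative. Either the slope is unbounded, or the bores converge to a \emph{gravity current}, in which one layer is stagnant and meets the wall at the angle of $60^\circ$ predicted by von K\'arm\'an~\cite{karman} and Benjamin~\cite{benjamin}. Computations~\cite{dv} show only the second possibility. The results of~\cite{cww} do not produce an overhanging bore, and they produce a gravity current only conditionally.

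Natural stratification is continuous, and in that setting less is known. Solitary waves of finite amplitude were constructed by Bona, Bose, and Turner~\cite{bbt} and by Amick~\cite{amick}; see also~\cite{tew,lf}, and~\cite{cwwstrat} for the problem with a free surface. What is understood about the shape of the largest waves comes mostly from computation, which shows two scenarios. The waves may broaden into a pair of bores~\cite{lw}. Alternatively, when the density gradient does not vanish at the wall, they may develop a trapped core there~\cite{tck,lamb}. Cores away from the wall have been linked to background shear~\cite{hll}. White and Helfrich~\cite{wh,hwcore} computed gravity currents and solitary waves with stagnant cores. We know of no proof that a solitary wave or bore in a continuously stratified fluid can overturn while its streamlines remain open, and of no construction of a gravity current in such a fluid.

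In this paper we give both. We also show that overturning is unavoidable for a natural class of density profiles: it occurs in \emph{every} sufficiently large monotone wave, however that wave was obtained. The mechanism has no counterpart in the two-layer model. A fast wave carries a large, nearly stagnant mass of bottom fluid. Buoyancy is ineffective very close to the bed, and so a thin tongue of lighter fluid penetrates beneath this mass.

\subsection{The internal wave problem}

Let $\D=\R\times(0,H)$ be a channel of depth $H$. In a frame moving with the wave, the Boussinesq equations are
\begin{equation}\label{boussinesq}
 u\cdot\nabla u+\nabla P=-\varrho\, e_2,\qquad u\cdot\nabla\varrho=0,\qquad \nabla\cdot u=0\qquad\text{in }\D,
\end{equation}
with $u$ tangent to the walls. Here $\varrho$ is the relative density excess multiplied by the gravitational acceleration. Upstream, as $x\to-\infty$, we require $u\to(c,0)$ and $\varrho\to\rho(y)$, where $c>0$ is the wave speed. The profile $\rho$ is determined by the \emph{buoyancy frequency} $N$ through
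\[
 \rho(y)=\int_y^\infty f(s)\,ds,\qquad f:=N^2 .
\]
We fix the stratification and regard $H$ as a parameter. Throughout, $f$ is Lipschitz continuous on $[0,\infty)$, and for some $d\in(0,\infty]$ and $C_0>0$,
\begin{equation}\label{standing}
 f>0\text{ on }(0,d),\qquad f=0\text{ on }[d,\infty),\qquad f(s)\le \bar f(s):=\frac{C_0}{(1+s)^{4}},\qquad \int_0^\infty f=1 .
\end{equation}
Thus $d$ is the thickness of the stratified layer. The last condition is a choice of units. Reflecting the channel gives the oceanic configuration, with waves of depression on a stratified layer near the surface.

Let $Y(x,y)$ be the upstream height of the streamline through $(x,y)$, so that $u=c(Y_y,-Y_x)$ and $\varrho=\rho(Y)$. Then \eqref{boussinesq} reduces to the Dubreil-Jacotin--Long equation~\cite{long}
\begin{equation}\label{djl}
 \Delta Y=\frac1{c^2}f(Y)(y-Y)\chi_{\{Y>0\}}\quad\text{in }\D,\qquad Y(x,0)=0,\qquad Y(x,H)=H .
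\end{equation}
The characteristic function allows a region $\{Y=0\}$ filled with stagnant fluid of the bottom density $\rho(0)$, as in~\cite{hwcore}. It is redundant when $f(0)=0$.

\begin{definition}
A \emph{monotone wave} is a solution $Y\not\equiv y$ of \eqref{djl}, of class $W^{2,p}_\loc(\overline\D)$ for all $p<\infty$, such that $0\le Y\le y$, such that $Y\to y$ uniformly as $x\to-\infty$, and which is of one of two types. It is a \emph{bore} if $Y_x\le0$ in $\D$. It is a \emph{solitary wave} if $Y$ is even in $x$ and $Y_x\le0$ for $x<0$. The wave is \emph{overturned} if $Y_y<0$ somewhere.
\end{definition}

The displacement, amplitude, and (for solitary waves) energy are
\[
 \delta:=y-Y,\qquad a:=\sup_\D\delta,\qquad E:=\frac12\int_\D|\nabla\delta|^2\,dx\,dy .
\]
An overturned wave does have heavy fluid above light fluid. Indeed, $Y_y$ is harmonic where $Y>d$, so by the maximum principle it is also negative at a point where $0<Y<d$, and there $\varrho_y>0$.

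We say that a wave has \emph{open streamlines} if $\nabla Y\ne0$ on $\overline\D$ and each level set of $Y$ is a single curve running from $x=-\infty$ to $x=+\infty$. The density and vorticity of such a wave are everywhere determined by the upstream state. If it is also overturned, then some density surface is an overhanging curve.

\subsection{Main results}

Our first two theorems concern profiles for which
\begin{equation}\label{simple}
 f(0)=0,\qquad \liminf_{s\searrow0}\frac{f(s)}s>0 .
\end{equation}
The first condition says that there is no diffusive flux of density through the bed, and the second says that the zero is simple. Examples are the Gaussian profile $\rho=e^{-y^2}$ and, with $d=1$, the profile $\rho=\cos^2(\pi y/2)$ on $[0,1]$.

\begin{theorem}[Overturning]\label{thm:overturn}
Assume \eqref{simple}. The following statements hold for every depth $H$.
\begin{enumerate}[label=\rm(\alph*)]
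\item \textup{(Fast waves)} For each $\Lambda>0$ there are $c_1,\kappa>0$, depending only on $\Lambda$ and $f$, such that every monotone wave with $c\ge c_1$ and $a\le\Lambda c^2$ is overturned. If it is a bore, one of its streamlines doubles back over a horizontal distance of at least $\kappa c^{8/3}$.
\item \textup{(Large waves)} Suppose that $d<\infty$. There is $a_1$, depending only on $f$, such that every monotone wave with $a\ge a_1$ or $c^2\ge a_1$ is overturned. If $H>2(a_1+d)$, then every bore is overturned.
\end{enumerate}
\end{theorem}

In particular, when $d<\infty$, overturning occurs along every family of monotone waves whose amplitude reaches $a_1$. The next theorem shows that such waves exist, and that overturning need not be accompanied by any degeneracy of the flow.

\begin{theorem}[Overhanging bores and solitary waves]\label{thm:examples}
Assume \eqref{simple}. There are $H_1,\kappa>0$, depending only on $f$, such that the following hold for $H\ge H_1$.
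\begin{enumerate}[label=\rm(\alph*)]
\item \textup{(Bores)} There is an overturned bore with open streamlines. One of them doubles back over a distance of at least $\kappa H^{4/3}$.
\item \textup{(Solitary waves)} For every $E\ge H^2$ there is an overturned solitary wave of energy $E$. It has open streamlines if $E$ is large enough, while for $E=H^2$ it has a cell of closed streamlines detached from the bed. If $d<\infty$, overturned solitary waves exist for every $E\ge H_1^2$.
\item \textup{(Full Euler equations)} For all sufficiently small $\gamma>0$, depending on $f$ and $H$, the steady inhomogeneous Euler equations with upstream density $1+\gamma\rho(y)$ have an overturned bore with open streamlines.
\end{enumerate}
\end{theorem}

These are classical solutions, and they are smooth if $f$ is. The picture changes when the stratification does not vanish at the bed. We call a bore a \emph{gravity current} if $Y$ vanishes somewhere in the open channel $\D$.

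\begin{theorem}[Gravity currents]\label{thm:gc}
Assume that $f(0)>0$.
\begin{enumerate}[label=\rm(\alph*)]
\item \textup{(Existence)} For all sufficiently large $H$ there is a gravity current, and its speed satisfies $c^2=H/4+O(1)$. If $f$ is nonincreasing, the current can be chosen so that it is not overturned.
\item \textup{(Right angle)} For any $H$ and any gravity current, there are $h\in(0,H)$ and $\Xi\in C^1([0,h))$ such that
\[
 \{Y=0\}\cap\D=\{x\ge\Xi(y),\ 0<y<h\},\qquad \Xi'(0)=0,\qquad \lim_{y\nearrow h}\Xi(y)=\infty .
\]
Thus the front meets the bed at $90^\circ$. If $r$ denotes the distance to the nose $(\Xi(0),0)$, then
\begin{equation}\label{nose}
 Y=\frac{f(0)}{2c^2}\,y\,(\Xi(0)-x)_+^2+o(r^3).
\end{equation}
\end{enumerate}
\end{theorem}

To leading order, the speed in part (a) is the one found by Benjamin~\cite{benjamin} for a homogeneous ambient fluid. The last statement of part (a) shows that \eqref{simple} cannot be dropped from Theorem~\ref{thm:overturn}.

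\begin{remark}
We estimate the length of the overhang, but we give no lower bound for the density inversion that is uniform in $c$. Profiles for which $N^2$ vanishes to higher order at the bed are not covered by these theorems.
\end{remark}

\subsection{Outline of the argument and plan of the paper}

Section~\ref{sec:prelim} collects background material and writes the momentum equation in terms of a stress tensor. In Section~\ref{sec:overturn} we test this tensor against a holomorphic vector field with a pole on the bed. All terms quadratic in the velocity cancel, except for the residue. The resulting identity shows that the flow along the bed can slow down only if a large mass of dense fluid is nearby. For a fast wave, we deduce that a square of side comparable to $c^2$ is filled with dense fluid, and that it lies within distance $O(c^2)$ of a point of the bed where the speed is still $c/2$.

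Overturning then follows by comparing two rates of decay. Under \eqref{simple}, equation \eqref{djl} behaves in the dense fluid like $\Delta Y=c^{-2}yY$. At the center of the square, $Y$ is therefore at most $\exp(-\kappa c^2)$. Near the bed the coefficient is much smaller, and $Y$ can decay only on the length scale $c^{2/3}$. Beneath the square it is thus at least $\exp(-Cc^{4/3})$, so it cannot be increasing in $y$.

The waves of Theorem~\ref{thm:examples} are constructed in Section~\ref{sec:exist}. Theorem~\ref{thm:gc} is proved in Section~\ref{sec:gc}. There we use the fact that $Y/y$ solves an obstacle problem in four dimensions, for which the nose is an interior point.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $B_r(z)$ for the ball of radius $r$ about $z$. The letters $C$ and $\kappa$ denote large and small positive constants that may change from line to line, and $A\lesssim B$ means $A\le CB$. For a monotone wave we set
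\[
 \mu:=c^{-2},\qquad m(x):=Y_y(x,0)\in[0,1],\qquad \sigma:=\rho(Y)-\rho(y)\in[0,1].
\]
Thus $cm$ is the speed on the bed and $\sigma$ is the density anomaly. The available potential energy density is
\[
 G(y,t):=\int_0^{\min\{t_+,y\}}f(y-s)\,s\,ds ,
\]
and we abbreviate $G=G(y,\delta)=\int_Y^yf(s)(y-s)\,ds$. Then
\begin{equation}\label{G}
 \nabla G=\sigma e_2-f(Y)\delta\,\nabla Y,\qquad 0\le G\le y\sigma,\qquad G\le\tfrac12\bar f(Y)\delta^2 .
\end{equation}
Let $M:=\int_0^\infty y\bar f((y-1)_+)\,dy$, so that $\int_0^\infty yf\,dy\le M$. Every $\varphi\in H^1_0(0,H)$ satisfies $\varphi(y)^2\le y\int\varphi_y^2$. Hence $\int f\varphi^2\le M\int\varphi_y^2$, and
\begin{equation}\label{small}
 \max\Big\{\int_0^Hf(y-\varphi)\varphi^2\,dy,\ 2\int_0^HG(y,\varphi)\,dy\Big\}\le M\int_0^H\varphi_y^2\,dy\qquad\text{if }0\le\varphi\le\min\{y,1\}.
\end{equation}
Finally, define
\[
 c_*^2:=\sup_{0\ne\varphi\in H^1_0(0,H)}\frac{2\int_0^HG(y,\varphi)\,dy}{\int_0^H\varphi_y^2\,dy}.
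\]
By Fubini's theorem, $2\int G(y,\varphi)\le\|\varphi\|_\infty^2\le\frac H4\int\varphi_y^2$. Taking $\varphi=\min\{y,H-y\}$ and using $G(y,y)\ge y-M$ gives a lower bound, so that
\begin{equation}\label{cstar}
 H/4-M\le c_*^2\le H/4 .
\end{equation}

\subsection{Some tools from elliptic theory}

We use the maximum principle, Harnack's inequality, and $W^{2,p}$ estimates as found in~\cite{gt}, and the Hopf lemma in $C^{1,\alpha}$ domains~\cite{an}. In particular, if $v\ge0$ and $|\Delta v|\le At^{-2}$ in $B_t(z)$, then
\begin{equation}\label{gradient}
 v+t|\nabla v|\le C\,(v(z)+A)\qquad\text{in }B_{t/2}(z).
\end{equation}
We also use the elementary nondegeneracy property of the obstacle problem. If $v\ge0$ in $B_t(z)\subset\R^n$ and $\Delta v\ge A>0$ where $v>0$, then
\begin{equation}\label{nondeg}
 v(z)>0\quad\Longrightarrow\quad\sup_{B_t(z)}v\ge \frac{At^2}{2n}.
\end{equation}
The following theorem is due to Caffarelli~\cite{caff77,caff98}; see~\cite{fgs} for variable right-hand sides.

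\begin{theorem}[Caffarelli]\label{thm:caff}
Let $U\ge0$ solve $\Delta U=g\chi_{\{U>0\}}$ near $z_0\in\partial\{U>0\}\subset\R^n$, where $g$ is positive and Lipschitz. Then $U(z_0+rz)/r^2$ converges in $C^1_\loc(\R^n)$ as $r\searrow0$, and one of the following holds.
\begin{enumerate}[label=\rm(\roman*)]
\item The limit is $\frac12g(z_0)(e\cdot z)_+^2$ for a unit vector $e$. Near $z_0$, the set $\{U>0\}$ is then a $C^{1,\alpha}$ domain with inner normal $e$ at $z_0$.
\item The limit is a nonnegative quadratic form with Laplacian $g(z_0)$.
\end{enumerate}
\end{theorem}

\subsection{Basic properties of monotone waves}

Since $\Delta\delta$ is bounded, $\delta$ is bounded in $C^{1,\alpha}(\overline\D)$ for every $\alpha<1$. It is superharmonic, so $\delta>0$ in $\D$. Equation \eqref{djl} is preserved under locally uniform limits, because the Laplacian of a $W^{2,p}$ function vanishes almost everywhere on its zero set.

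Define the \emph{crest profile} $Y^*(y):=\inf_xY(x,y)$, and put $\delta^*:=y-Y^*$. For a solitary wave $Y^*=Y(0,\cdot)$. For a bore, the translates of $Y$ converge in $C^1$ to $Y^*$ as $x\to+\infty$. In that case $Y^*$ solves \eqref{djl}, so it is convex and nondecreasing.

The \emph{stress tensor} is
\[
 T:=\nabla Y\otimes\nabla Y-\big(\tfrac12|\nabla Y|^2-\mu G\big)I .
\]
Since $\nabla Y=0$ on $\{Y=0\}\cap\D$, equations \eqref{djl} and \eqref{G} give
\begin{equation}\label{stress}
 \nabla\cdot T=\mu\sigma e_2,\qquad \operatorname{tr}T=2\mu G .
\end{equation}
The first identity is the momentum equation in \eqref{boussinesq}, with $P=-\frac12c^2|\nabla Y|^2-G-\int_0^y\rho$. Monotone waves therefore solve \eqref{boussinesq} throughout $\D$, including across the boundary of a stagnant region.

On the walls $T_{12}=0$, so the \emph{flow force} $\int_0^HT_{11}\,dy$ is independent of $x$. Its upstream value is $-H/2$. Equivalently,
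\begin{equation}\label{flowforce}
 \int_0^H(\delta_y^2-\delta_x^2)\,dy=2\mu\int_0^HG\,dy\qquad\text{for all }x .
\end{equation}
At the crest, or far downstream, this becomes
\begin{equation}\label{crest}
 \int_0^H(\delta^*_y)^2\,dy=2\mu\int_0^HG(y,\delta^*)\,dy .
\end{equation}
In particular $c\le c_*$.

\begin{lemma}[Streamlines]\label{lem:stream}
Let $Y$ be a monotone wave.
\begin{enumerate}[label=\rm(\alph*)]
\item In $\{Y>0\}\cap\D$, the function $w=-Y_x$ satisfies $|\Delta w|\le C|w|$. It is positive there for a bore, and positive on the part where $x<0$ for a solitary wave.
\item Suppose that $f(0)=0$. Then $Y\in C^{2,\alpha}$ and $Y>0$ in $\D$. Every bore has open streamlines, and so does every solitary wave with $Y^*_y>0$ on $[0,H]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inequality in (a) follows by taking difference quotients in \eqref{djl}. The sets in question are connected, because each of their points is joined to the far upstream region by a horizontal ray. As $w\ge0$ and $w\not\equiv0$, the strong maximum principle gives (a).

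If $f(0)=0$, the right-hand side of \eqref{djl} is Lipschitz and $\Delta Y\le CY$. Hence $Y\in C^{2,\alpha}$, $Y>0$ in $\D$, and $m>0$. On the lid, $Y_y\ge1$. The same argument and convexity show that
\begin{equation}\label{ode}
 \text{every $x$-independent solution of \eqref{djl} with $0\le Y\le y$ has $Y_y>0$ on $[0,H]$.}
\end{equation}
In the two cases named in (b), it follows that $Y$ has no critical point and that $Y_y>0$ for large $|x|$. Each level set is thus a one-dimensional manifold with exactly one end in each direction. A closed component would enclose a critical point, so the level set is a single curve.
\end{proof}

\section{Overturning}\label{sec:overturn}

In this section, constants depend only on $f$ and, where it appears, on $\Lambda$. They never depend on $H$.

\subsection{The velocity on the bed}

Chen, Walsh, and Wheeler~\cite{cww} control the velocity near a stagnation point by testing the stress tensor against linear vector fields; see also~\cite{dyz} for a related use of the Hopf differential. We use a vector field with a pole.

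\begin{lemma}[Bed velocity]\label{lem:bed}
For every monotone wave and every $x_0\in\R$,
\begin{equation}\label{poisson}
 1-m(x_0)^2\le\frac{3\pi}2\,\mu\int_\D\frac{\sigma\,y}{(x-x_0)^2+y^2}\,dx\,dy .
\end{equation}
\end{lemma}

\begin{proof}
Put $z=x-x_0+iy$, $k=\pi/(2H)$, and $\phi(z)=k\coth kz$. We identify $\phi$ with the vector field $(\re\phi,\im\phi)$. Since $\phi$ is holomorphic and $T$ is symmetric, \eqref{stress} gives
\[
 \nabla\cdot(T\phi)=\mu\,(2G\re\phi'+\sigma\im\phi).
\]
Integrate over the part of $\D$ where $|z|>r$ and $|x-x_0|<L$. The walls contribute nothing, because $\im\phi=T_{12}=0$ there. As $L\to\infty$ we have $\phi\to\pm k$ on the two vertical sides, which together contribute $2k\int_0^HT_{11}\,dy=-\pi/2$. Near the pole, $\phi=1/z+O(|z|)$ and $T=\frac12m(x_0)^2\operatorname{diag}(-1,1)+o(1)$. The semicircle therefore contributes $\frac\pi2m(x_0)^2$ as $r\searrow0$. Thus
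\begin{equation}\label{identity}
 \frac\pi2\big(m(x_0)^2-1\big)=\mu\int_\D(2G\re\phi'+\sigma\im\phi)\,dx\,dy .
\end{equation}
In $\D$ we have $|\sinh kz|^2=\sinh^2k(x-x_0)+\sin^2ky\ge4k^2|z|^2/\pi^2$, and so
\[
 |\phi'|=\frac{k^2}{|\sinh kz|^2}\le\frac{\pi^2}{4|z|^2},\qquad|\im\phi|=\frac{k\sin2ky}{2|\sinh kz|^2}\le\frac{\pi^2y}{4|z|^2}.
\]
Since $0\le G\le y\sigma$, the bound \eqref{poisson} follows from \eqref{identity}.
\end{proof}

\begin{lemma}\label{lem:near}
There is $\kappa_0>0$ such that, if $m(x_0)\ge1/2$, then $Y(x_0,y)\ge y/4$ for $0\le y\le\min\{\kappa_0c,H\}$.
\end{lemma}

\begin{proof}
Extend $\delta$ to $\R^2$ by repeated odd reflection in the walls. Then $|\delta|\le|y|$ and $|\Delta\delta|\le\mu\|f\|_\infty|\delta|$. The function $c^{-1}\delta(x_0+cx,cy)$ and its Laplacian are therefore uniformly bounded in $B_2(0)$. The interior $C^{1,1/2}$ estimate gives $|Y_y(x_0,y)-m(x_0)|\le C(y/c)^{1/2}$ for $y\le\min\{c,H\}$, and the claim follows by integration.
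\end{proof}

\subsection{The core of a fast wave}

The next result does not require \eqref{simple}, and we will use it again for gravity currents.

\begin{theorem}[Core]\label{thm:core}
Given $\Lambda>0$, there are $c_1,\kappa_1,K>0$ and $S\in(0,d)$ with the following property. Let $Y$ be a monotone wave with $c\ge c_1$ and $a\le\Lambda c^2$ whose crest profile is nondecreasing. Then $m(x_0)=1/2$ for some $x_0$, and there is a closed square
\[
 Q\subset\D\cap\{|x-x_0|\le Kc^2,\ y\ge\kappa_1c^2\}
\]
of side $\kappa_1c^2$ on which $Y\le S$.
\end{theorem}

\begin{proof}
\emph{Step 1: the flow on the bed slows down.} Suppose that $m>1/2$ everywhere. By Lemma~\ref{lem:near} and the monotonicity of $Y^*$, we have $Y^*\ge\frac14\min\{y,\kappa_0c\}$. Also $Y^*\ge y/2$ for $y\ge2a$. Insert the last bound of \eqref{G} and the inequality $\delta^*(y)^2\le y\int(\delta_y^*)^2$ into \eqref{crest}. This gives
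\[
 c^2\le\int_0^Hy\bar f(Y^*)\,dy\le\int_0^\infty y\bar f(y/4)\,dy+2a^2\bar f(\kappa_0c/4)\lesssim1,
\]
which is false for large $c$. Since $m\to1$ upstream, there is a point $x_0$ with $m(x_0)=1/2$. For a solitary wave we take $x_0\le0$.

\emph{Step 2: there is dense fluid nearby.} By Lemma~\ref{lem:bed},
\begin{equation}\label{mass}
 \mu\int_\D\frac{\sigma y}{(x-x_0)^2+y^2}\,dx\,dy\ge\frac1{2\pi}.
\end{equation}
The kernel has integral $\pi$ on each horizontal line, and $\sigma\le\rho(Y)\le1$. For $\theta,K_0>0$ and $S_0\in(0,d)$, the contributions to \eqref{mass} of the following regions are therefore bounded as shown:
\begin{align*}
 &\{y\le\theta c^2\}\cup\{y\ge H-\theta c^2\}: &&2\pi\theta,\\
 &\{y\ge2\Lambda c^2\},\text{ where }Y\ge y/2: &&2\pi M\mu,\\
 &\{y\le2\Lambda c^2,\ |x-x_0|\ge K_0c^2\}: &&4\Lambda^2/K_0,\\
 &\{y\le2\Lambda c^2,\ Y\ge S_0\}: &&2\pi\Lambda\rho(S_0).
\end{align*}
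Fix $\theta$, $K_0$, and $S_0$ so that the sum is at most $1/(4\pi)$ for large $c$, and let
\[
 J:=\big[\theta c^2,\ \min\{2\Lambda c^2,H-\theta c^2\}\big].
\]
For $y\in J$ the kernel is at most $1/(\theta c^2)$. Hence the set where $|x-x_0|\le K_0c^2$, $y\in J$, and $Y\le S_0$ has area at least $\theta c^4/(4\pi)$.

For a solitary wave, evenness and $x_0\le0$ imply that at least half of this area lies in $\{x\le0\}$. At least a quarter then lies in $\{x\le-2b\}$, where $b:=\theta c^2/(64\pi\Lambda)$. In both cases Fubini's theorem gives $x_1$ with $|x_1-x_0|\le K_0c^2$ such that $Y_x\le0$ for $x\le x_1+2b$ and
\[
 A:=\{y\in J:Y(x_1,y)\le S_0\}\qquad\text{has measure }|A|\gtrsim c^2 .
\]

\emph{Step 3: the dense fluid contains a square.} Fix $S\in(S_0,d)$ and let
\[
 F:=\{y\in J:Y(x_1+b,y)\le S\}\supset A,\qquad R:=[x_1,x_1+b]\times J .
\]
Suppose that $n$ distinct components of $F$ meet $A$. For every $x\in[x_1,x_1+b]$ we have $Y(x,\cdot)\le S_0$ on $A$ and $Y(x,\cdot)>S$ on $J\setminus F$. So $Y(x,\cdot)$ crosses the interval $[S_0,S]$ at least $n-1$ times. Within unit distance of $R$ we have $|\Delta Y|\lesssim1$, so \eqref{gradient} gives $|\nabla Y|\lesssim1$ on $R\cap\{Y\le S\}$. Each crossing thus has length $\gtrsim1$. Along it $\delta\ge\theta c^2/2$ for large $c$, and hence $\Delta Y\gtrsim1$. As $\Delta Y\ge0$ everywhere,
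\[
 \int_R\Delta Y\,dx\,dy\gtrsim(n-1)c^2 .
\]
On the other hand, take a cutoff function $\zeta\ge0$ equal to $1$ on $R$, supported within distance $\theta c^2/2$ of $R$, and with $|\Delta\zeta|\lesssim c^{-4}$. Since $Y\le y\lesssim c^2$ on its support,
\[
 \int_R\Delta Y\,dx\,dy\le\int_\D Y\Delta\zeta\,dx\,dy\lesssim c^2 .
\]
Therefore $n\lesssim1$, and some component $J'$ of $F$ has length $\gtrsim c^2$. By monotonicity in $x$, we have $Y\le S$ on $[x_1+b,x_1+2b]\times J'$. This rectangle contains the required square.
\end{proof}

We now show that lighter fluid passes beneath the core.

\begin{lemma}[Tongue]\label{lem:tongue}
Assume \eqref{simple}. In the setting of Theorem~\ref{thm:core}, let $(x_Q,y_Q)$ be the center of $Q$ and put $\ell:=c^{2/3}$. There is $\kappa_2>0$ such that, after increasing $c_1$, we have $\ell<y_Q$ and
\begin{equation}\label{tongue}
 Y(x,\ell)>Y(x_Q,y_Q)\qquad\text{whenever }|x-x_0|\le\kappa_2c^{8/3}.
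\end{equation}
\end{lemma}

\begin{proof}
By \eqref{standing} and \eqref{simple}, $f(s)\gtrsim s$ on $[0,S]$. In $Q$ we have $\mu\delta\ge\kappa_1/2$ for large $c$. Hence $\Delta Y\ge2k^2Y$ in $Q$, with $k>0$ independent of $c$. Comparison with a multiple of $\cosh k(x-x_Q)\cosh k(y-y_Q)$ gives
\begin{equation}\label{upper}
 Y(x_Q,y_Q)\le\frac S{\cosh(k\kappa_1c^2/2)}\le e^{-\kappa c^2}.
\end{equation}

For large $c$, each ball $B_\ell(x,\ell)$ lies in $\D$, because $H\ge\kappa_1c^2$. In this ball $Y$ is a positive solution of $\Delta Y=VY$, where
\[
 0\le V=\mu\delta f(Y)/Y\lesssim\mu\ell=\ell^{-2}.
\]
Here we used that $f$ is Lipschitz and $f(0)=0$. Harnack's inequality therefore holds on $B_{\ell/2}(x,\ell)$ with a constant independent of $c$ and $x$. Moreover $Y(x_0,\ell)\ge\ell/4\ge1$ by Lemma~\ref{lem:near}, since $\ell\le\kappa_0c$ for large $c$. A chain of such balls yields
\[
 Y(x,\ell)\ge\exp\big(-C(1+|x-x_0|/\ell)\big).
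\]
This exceeds the bound in \eqref{upper} when $|x-x_0|\le\kappa_2c^2\ell$, provided $\kappa_2$ is small and $c$ is large.
\end{proof}

\subsection{An amplitude bound}

For a stratified layer of finite thickness, the hypothesis $a\le\Lambda c^2$ holds automatically unless the wave is already overturned.

\begin{lemma}[Amplitude]\label{lem:amp}
Suppose that $f(0)=0$, $d<\infty$, and $H\ge2d$. There is $\Lambda_0$, depending only on $f$, such that every monotone wave with $Y_y\ge0$ satisfies $a\le\Lambda_0c^2$.
\end{lemma}

\begin{proof}
Multiplying $-\Delta\delta=\mu f(Y)\delta$ by $\zeta^2/\delta$ gives $\mu\int f(Y)\zeta^2\le\int|\nabla\zeta|^2$ for $\zeta\in C_c^\infty(\D)$. Fix $\zeta\ne0$ supported in $\R\times(0,d)$ and translate it upstream. This shows that $c\gtrsim1$. For $0<S\le d$, let
\[
 y_S:=\max\{y:Y^*(y)\le S\}.
\]
Above the height $y_d$ the function $\delta$ is harmonic, so $a\le y_d$ by the maximum principle. It remains to prove that $y_d\lesssim c^2$.

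\emph{Step 1: for each $S<d$, we have $y_S\le C_Sc^2$.} In this step constants may depend on $S$. Put $r=y_S$ and $t=c/\sqrt r$. If $r\le8d$ or $t\ge r/100$, the claim follows from $c\gtrsim1$, so assume otherwise. There is a point $z'$ at height $r/2$ with $Y(z')=S$. For a bore, this uses $Y^*(r/2)\le S/2$, which holds by convexity.

Since $Y_y\ge0$, each circle $\partial B_{jt}(z')$ with $1\le j\le r/(8t)$ contains a point $z_j$ where $Y=S$. The balls $B_{t/2}(z_j)$ are disjoint and lie in $B_{r/4}(z')$. There $r/8\le\delta\le r$, and so $|\Delta Y|\lesssim\mu r=t^{-2}$. By \eqref{gradient}, $Y$ stays in a fixed compact subinterval of $(0,d)$ on $B_{\kappa t}(z_j)$. Hence $\Delta Y\gtrsim t^{-2}$ on these smaller balls. Summing over $j$ and then using a cutoff function, we obtain
\[
 \frac rt\lesssim\int_{B_{r/4}(z')}\Delta Y\,dx\,dy\lesssim\sup_{B_{r/2}(z')}Y\le r .
\]
Thus $t\gtrsim1$, which is the claim.

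\emph{Step 2: the set $\{Y\le d\}$ is low or narrow.} Fix $W=C_1c^2$ with $W>4\max\{y_{d/2},d\}$. Suppose that $Y\le d$ on a half-disc of radius $W$ centered on the bed. As $Y$ is subharmonic and vanishes on the bed, $Y\le\frac{4d}\pi\arctan(y/W)$ on the vertical radius. Then $y_{d/2}\ge W/4$, a contradiction. So there is no such half-disc.

For a bore, $Y^*<d$ below $y_d$ by convexity. It follows that $y_d\le W$, and we are done. For a solitary wave, write $b=y_d$ and assume $b>W$. Monotonicity in $x$ and $y$ gives
\[
 \{Y\le d\}\subset\Sigma:=\{y\le W\}\cup\{|x|\le W,\ y\le b\}.
\]

\emph{Step 3: a narrow spike is impossible.} Let $p=\im\sqrt{(x+iy)^2+b^2}$ be the stream function of the flow past the vertical plate $\{0\}\times[0,b]$. It is harmonic off the plate and satisfies $0\le p\le y$. For $y\le b$ the radicand has nonnegative real part, and so $p^2\le|x|y$. Hence $p\le\sqrt{bW}$ on $\Sigma$. Since $Y$ is harmonic outside $\Sigma$, and $Y=y$ on the lid and at infinity, the maximum principle gives $Y\ge p-\sqrt{bW}$.

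If $b+2W\le H$, it follows that $Y^*(b+2W)\ge\sqrt{bW}$. Otherwise we use $Y^*(H)=H\ge\sqrt{bW}$. In both cases $Y^*$ rises from $d\le\frac14\sqrt{bW}$ to at least $\sqrt{bW}$ over a distance of at most $2W$. Therefore
\begin{equation}\label{steep}
 \max(Y^*_y)^2\ge\frac{9b}{64W}=\frac{9\mu b}{64C_1}.
\end{equation}
On the crest line $Y_{xx}\ge0$, so $Y^*_{yy}\le\mu yf(Y^*)$. Multiply by $2Y_y^*\ge0$, integrate, and split the integral at $y_S$. For every $S<d$ this gives
\[
 \max(Y^*_y)^2\le1+2\mu y_S+2\mu b\rho(S)\le1+2C_S+2\mu b\rho(S).
\]
Choose $S$ so close to $d$ that $2\rho(S)\le9/(128C_1)$. Comparison with \eqref{steep} shows that $\mu b\lesssim1$.
\end{proof}

\subsection{Proof of overturning}

\begin{proof}[Proof of Theorem~\ref{thm:overturn}]
(a) If the crest profile is not nondecreasing, the wave is overturned. Otherwise Theorem~\ref{thm:core} and Lemma~\ref{lem:tongue} apply. For large $c$ we have $Kc^2\le\frac12\kappa_2c^{8/3}$, so \eqref{tongue} holds at $x=x_Q$. Since $\ell<y_Q$, the wave is again overturned.

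For a bore the crest profile is always nondecreasing. Let $x'=x_0+\kappa_2c^{8/3}$ and $s=Y(x',\ell)$. Then $Y(x_Q,y_Q)<s<y_Q$, so $Y(x'',y_Q)=s$ for some $x''<x_Q$. By Lemma~\ref{lem:stream}, the level set $\{Y=s\}$ is a single streamline, along which the fluid rises. It passes first through $(x',\ell)$ and later through $(x'',y_Q)$, and $x'-x''\ge\frac12\kappa_2c^{8/3}$.

(b) Consider a monotone wave that is not overturned. If $H<2d$, then $a<2d$, and $c^2<d$ by \eqref{cstar}. If $H\ge2d$, then $a\le\Lambda_0c^2$ by Lemma~\ref{lem:amp}, so $c<c_1(\Lambda_0)$ by part (a). In both cases $a$ and $c^2$ are less than a constant $a_1$ depending only on $f$.

Suppose in addition that the wave is a bore, and write $\varphi=\delta^*$. We use the conjugate flow identity $\int_0^H\varphi_y^3\,dy=0$, for which see Lamb and Wan~\cite{lw}. To derive it, note that $\int_{Y^*}^yf(s)(y-s)^2\,ds$ vanishes on both walls and has derivative $2G-f(Y^*)\varphi^2Y_y^*$. Multiplying $-\varphi_{yy}=\mu f(Y^*)\varphi$ by $\varphi\varphi_y=\varphi(1-Y_y^*)$ and using \eqref{crest} therefore gives
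\[
 \frac12\int_0^H\varphi_y^3\,dy=\int_0^H\varphi_y^2\,dy-2\mu\int_0^HG\,dy=0 .
\]
Let $b=a_1+d$ and assume $H>b$. The function $\varphi$ is concave, has maximum $a$, and is linear on $[b,H]$. So its maximum is attained in $[0,b]$, and $\varphi_y\ge-a/(H-b)$. By H\"older's inequality,
\[
 \frac{a^3}{b^2}\le\int_0^H(\varphi_y)_+^3\,dy=\int_0^H(\varphi_y)_-^3\,dy\le\frac{a^3}{(H-b)^2}.
\]
Hence $H\le2b$.
\end{proof}

If a solitary wave is not too broad, the tongues entering from its two sides meet beneath the crest.

\begin{corollary}[Detached cores]\label{cor:cell}
Assume \eqref{simple} and let $\Lambda>0$. There are $c_1,\kappa>0$ such that every solitary wave with $c\ge c_1$, $a\le\Lambda c^2$, and $E\le\kappa c^{14/3}$ has a cell of closed streamlines at a positive distance from the bed.
\end{corollary}

\begin{proof}
Suppose that $Y^*$ is nondecreasing. Then $Y(0,\ell)\le Y(0,y_Q)\le Y(x_Q,y_Q)$, so \eqref{tongue} forces $|x_0|>\kappa_2c^{8/3}$. Hence $|x_Q|\gtrsim c^{8/3}$. For $|x|\le|x_Q|$ we have $\delta(x,y_Q)\ge y_Q/2$, and therefore $\int_0^H\delta_y^2\,dy\ge y_Q/4\gtrsim c^2$. Thus $E\gtrsim c^{14/3}$, which is excluded if $\kappa$ is small.

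There are consequently heights $y_1<y_2$ with $Y^*(y_1)>Y^*(y_2)$. Let $s$ lie strictly between these values. Then $Y>s$ on the line $y=y_1$, on the lid, and for $y\ge y_1$ and $|x|$ large. The component of $\{Y<s\}$ containing $(0,y_2)$ is thus compactly contained in $\R\times(y_1,H)$. By Sard's theorem, it is bounded by closed streamlines for almost every such $s$.
\end{proof}

\section{Overhanging bores and solitary waves}\label{sec:exist}

\subsection{Construction of fast waves}

We use a constrained variational problem of the type introduced in~\cite{bbt,tew}. We give a full proof, since we need to allow stagnant regions and to keep track of the speed.

\begin{theorem}[Existence]\label{thm:exist}
Let $H\ge20M$.
\begin{enumerate}[label=\rm(\alph*)]
\item For every $E\ge(20M)^2$ there is a solitary wave of energy $E$ whose speed satisfies $c_E^2\ge\frac1{10}\min\{\sqrt E,H\}$. Moreover $c_E\to c_*$ as $E\to\infty$.
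\item There is a bore with speed $c_*$.
\item If $f$ is nonincreasing, these waves can be chosen with $Y_y\ge0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $\delta\in H^1_0(\D)$ let
\[
 \mathcal E(\delta):=\frac12\int_\D|\nabla\delta|^2,\qquad\Pi(\delta):=\int_\D G(y,\delta),\qquad\lambda_E:=\frac1E\sup_{\mathcal E(\delta)\le E}\Pi(\delta).
\]
Stretching $\delta$ horizontally by a factor $t\ge1$ multiplies $\Pi$ by $t$ and $\mathcal E$ by at most $t$. So $\lambda_E$ is nondecreasing in $E$. Clearly $\lambda_E\le c_*^2$. Test functions that equal a fixed profile on a long interval show that $\lambda_E\to c_*^2$ as $E\to\infty$.

Let $r=\frac12\min\{\sqrt E,H\}$. The function $(\min\{y,2r-|x|,2r-y\})_+$ has $\mathcal E\le4r^2$. It equals $y$ on $[-r,r]\times[0,r]$, so it has $\Pi\ge r^3-2Mr^2$. Hence
\begin{equation}\label{lambda}
 \lambda_E\ge\lambda_{4r^2}\ge\frac r4-\frac M2\ge\frac1{10}\min\{\sqrt E,H\}\ge2M .
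\end{equation}

\emph{Step 1: a maximizer.} Replacing $\delta$ by $\min\{\delta_+,y\}$ preserves $\Pi$. It does not increase $\mathcal E$, because $\partial_y(\delta-y)_+$ has integral zero on vertical lines. Steiner symmetrization in $x$ has the same two properties~\cite{bs}. We may thus take a maximizing sequence with $0\le\delta_n\le y$ that is even in $x$ and nonincreasing in $|x|$. Then $\delta_n\le C|x|^{-1/2}$ with $C=C(E,H)$. A subsequence therefore converges to some $\delta$ weakly in $H^1_0$ and strongly in $L^3$.

Put $E'=\mathcal E(\delta)\le E$. For $0\le t\le y$ we have $G(y,t)=\frac12f(y)t^2+O(t^3)$. It follows that
\[
 \lambda_EE=\lim\Pi(\delta_n)=\Pi(\delta)+\lim\frac12\int_\D f(y)(\delta_n-\delta)^2\le\lambda_EE'+M(E-E').
\]
By \eqref{lambda}, $E'=E$ and $\delta$ is a maximizer.

\emph{Step 2: the equation.} Let $g=f(y-\delta)\delta$. Let $\mathcal K\subset L^2(\D)$ be the set of products $\chi g$, where $0\le\chi\le1$ and $\chi=1$ on $\{\delta<y\}$. This set is convex and weakly compact. The one-sided derivative of $\Pi$ at $\delta$ in a direction $v$ is $\min_{k\in\mathcal K}\int kv$. If $\int\nabla\delta\cdot\nabla v=0$, then $\mathcal E(\delta+tv)=E+O(t^2)$, so this derivative is nonpositive by maximality. By the Hahn--Banach theorem, $\mathcal K$ must then meet the line spanned by $\Delta\delta$ in $H^{-1}(\D)$. That is, $-\lambda\Delta\delta=\chi g$ for some $\lambda\in\R$ and some such $\chi$.

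Testing with $\delta$ gives $2\lambda E\ge\int_{\{\delta<y\}}g\delta$. This integral is positive. Indeed, $\Pi(\delta)>0$, and on almost every vertical line where $G\not\equiv0$, the continuous function $Y=y-\delta$ takes values in $(0,\min\{d,y\})$. So we may write $\lambda=c_E^2>0$. Now $\Delta Y$ is bounded, so $Y\in W^{2,p}_\loc$ and $\Delta Y=0$ almost everywhere on $\{Y=0\}$. Thus $Y$ solves \eqref{djl}. Since $\delta\in L^2$ is uniformly continuous, it decays at infinity, and $Y$ is a solitary wave.

Integrating \eqref{flowforce} in $x$ gives $\Pi(\delta)\le c_E^2E$. Hence $\lambda_E\le c_E^2\le c_*^2$, which proves (a).

\emph{Step 3: the bore.} Let $\delta_n$ be the solitary waves just constructed, with $E_n\to\infty$. Their speeds satisfy $c^2\ge2M$, so their amplitudes exceed $1$ by \eqref{small} and \eqref{crest}. Choose $x_n<0$ with $\max_y\delta_n(x_n,y)=1$. Test the equation with $\delta_n$, and apply \eqref{small} where $|x|>|x_n|$. This gives $2E_n\le C(H)|x_n|+E_n$, so $x_n\to-\infty$.

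A subsequence of $\delta_n(\cdot+x_n,\cdot)$ therefore converges in $C^1_\loc(\overline\D)$ to a solution with speed $c_*$. It is nondecreasing in $x$, satisfies \eqref{flowforce}, and has $\max_y\delta(0,y)=1$. Its upstream limit $\varphi$ satisfies $\varphi\le1$ and $c_*^2\int\varphi_y^2=2\int G(y,\varphi)$. By \eqref{small}, $\varphi=0$. This proves (b).

\emph{Step 4: nonincreasing $f$.} Regard $V=\delta/y$ as a function of $(x,\xi)\in\R\times\R^3$ with $y=|\xi|<H$. Then
\[
 \mathcal E(\delta)=\frac1{8\pi}\int|\nabla V|^2\,dx\,d\xi,\qquad\Pi(\delta)=\frac1{4\pi}\int_0^1\int_{\{V>s\}}f\big((1-s)|\xi|\big)\,s\,dx\,d\xi\,ds .
\]
Schwarz symmetrization in $\xi$ does not increase $\mathcal E$~\cite{bs}. If $f$ is nonincreasing, it does not decrease $\Pi$. It also preserves evenness and monotonicity in $x$. We may therefore assume in Step 1 that $\delta_n/y$ is nonincreasing in $y$. This property survives all the limits taken above, and it implies that $Y=y(1-V)$ is nondecreasing in $y$.
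\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}\textup{(a)} and \textup{(b)}]
The bore of Theorem~\ref{thm:exist}, and the solitary waves with $E\ge H^2$, satisfy $a\le H\le10c^2$. For large $H$, they are overturned by Theorem~\ref{thm:overturn}(a) with $\Lambda=10$. That theorem and Lemma~\ref{lem:stream} give the remaining statements about the bore. When $d<\infty$, Theorem~\ref{thm:overturn}(b) applies as soon as $\min\{\sqrt E,H\}\ge\max\{10a_1,20M\}$. When $E=H^2$ we have $E\le100c^4$, so Corollary~\ref{cor:cell} applies for large $H$.

Finally, fix $H$ and let $E_n\to\infty$. Along a subsequence, the profiles $\delta_n^*$ converge in $C^1$ to some $\varphi$. By \eqref{crest}, the functional $\int_0^H(\frac12c_*^2\varphi_y^2-G(y,\varphi))\,dy$ vanishes at $\varphi$. This functional is nonnegative on $H_0^1(0,H)$, and it is $C^1$ because $f(0)=0$. So $y-\varphi$ solves \eqref{djl}, and it has positive derivative by \eqref{ode}. It follows that $Y_y^*>0$ for all sufficiently large $E$. By Lemma~\ref{lem:stream}, these waves have open streamlines.
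\end{proof}

\subsection{The full Euler equations}

Because Theorem~\ref{thm:overturn} applies to every bore of speed $c_*$, we can leave the Boussinesq regime by compactness, without studying a linearized operator. The construction on long rectangles below is modeled on that of Berestycki and Nirenberg~\cite{bn}.

\begin{proof}[Proof of Theorem~\ref{thm:examples}\textup{(c)}]
Here constants may depend on $H$. Let $0<\gamma<1$ and $r(s):=1+\gamma\rho(s_+)$. After rescaling the velocity, we may take the gravitational acceleration to be $1/\gamma$. With velocity $c(Y_y,-Y_x)$ and density $r(Y)$, the Euler equations reduce to Long's equation~\cite{long}. In terms of $\Psi(s):=\int_0^s\sqrt r$, it reads
\begin{equation}\label{long}
 \Delta\big(\Psi(Y)\big)=\frac{f(Y)}{\sqrt{r(Y)}}\Big(\mu(y-Y)-\frac\gamma2\Big).
\end{equation}
This is the Euler--Lagrange equation for the density $\frac12r(Y)|\nabla\delta|^2-\mu G$. The corresponding conserved quantity is
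\[
 \mathcal S:=\mathcal J(\delta(x,\cdot))-\frac12\int_0^Hr(Y)\delta_x^2\,dy,\qquad\mathcal J(\varphi):=\int_0^H\Big(\frac12r(y-\varphi)\varphi_y^2-\mu G(y,\varphi)\Big)dy .
\]

Choose $c^2$ to be the supremum of $2\int G(y,\varphi)/\int r(y-\varphi)\varphi_y^2$ over $H^1_0(0,H)\setminus\{0\}$. Then $\mathcal J\ge0$ and $M<c_*^2/(1+\gamma)\le c^2\le c_*^2$. As before, we may truncate a maximizing sequence so that $0\le\varphi_n\le y$. It is bounded in $H^1$ because $G$ is bounded, and eventually $\max\varphi_n>1$ by \eqref{small}. So there is a maximizer $\varphi$, and $\max\varphi>1$ by \eqref{small} again. It satisfies $\mathcal J(\varphi)=0$, and hence $y-\varphi$ solves \eqref{long}.

In the variable $w=\Psi(y)-\Psi(Y)$, equation \eqref{long} has the form $-\Delta w=k(y,w)$ with $k$ Lipschitz. It has the ordered solutions $0$ and $w^+:=\Psi(y)-\Psi(y-\varphi)$. On $(-L,L)\times(0,H)$, prescribe $w=w^+$ on the right edge and $w=0$ on the rest of the boundary. Starting from $w_0=0$, solve
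\[
 (K-\Delta)w_{n+1}=Kw_n+k(y,w_n),
\]
where $K$ exceeds the Lipschitz constant of $k$. The maximum principle gives $0\le w_n\le w_{n+1}\le w^+$. Applied to $w_{n+1}(x+t,y)-w_{n+1}(x,y)$, it also shows inductively that each $w_n$ is nondecreasing in $x$.

The limit is a solution of \eqref{long} with $0\le\delta\le\varphi$ and $\delta_x\ge0$. It is bounded in $C^{1,\alpha}$ uniformly in $L$ and $\gamma$; near the corners this follows by odd reflection of $w$ or $w^+-w$. In particular $\iint\delta_x^2\le C\iint\delta_x\le C$. Averaging in $x$ gives $\mathcal S\ge-C/L$, while evaluation on the left edge gives $\mathcal S\le0$.

Translate the solution so that $\max_y\delta(0,y)=1$, and let $L\to\infty$ along a subsequence. The limit has $\mathcal S=0$. If a vertical edge remained at finite distance, then $\delta_x$ would vanish on it, since $\mathcal J=0$ there. This contradicts the Hopf lemma for $w$ or $w^+-w$. So the limit is defined on all of $\D$. Its upstream profile is at most $1$ and is a zero of $\mathcal J$, so it vanishes by \eqref{small}. We have obtained a bore $Y^\gamma$ for \eqref{long}.

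Along any sequence $\gamma\to0$, a subsequence of $Y^\gamma$ converges in $C^1_\loc(\overline\D)$ to a solution of \eqref{djl} with speed $c_*$. The limit is monotone in $x$, satisfies \eqref{flowforce}, and has $\max_y\delta(0,y)=1$. As in Step 3 above, it is a bore. It is overturned by Theorem~\ref{thm:overturn}(a). Hence $Y^\gamma$ is overturned for all small $\gamma$. Similarly, the downstream profiles of $Y^\gamma$ subconverge in $C^1$ to $x$-independent solutions of \eqref{djl}. By \eqref{ode}, they have positive derivative for small $\gamma$. The proof of Lemma~\ref{lem:stream}, applied to $\Psi(Y^\gamma)$, now shows that the streamlines are open.
\end{proof}

\section{Gravity currents and the right angle}\label{sec:gc}

Throughout this section $f(0)>0$.

\subsection{Existence}

\begin{proof}[Proof of Theorem~\ref{thm:gc}\textup{(a)}]
Take the bore of Theorem~\ref{thm:exist}. Its speed is estimated in \eqref{cstar}, and it can be chosen with $Y_y\ge0$ if $f$ is nonincreasing. For large $H$, Theorem~\ref{thm:core} applies with $\Lambda=10$. Since $f$ has a positive minimum on $[0,S]$, we have $\Delta Y\ge\kappa$ on $Q\cap\{Y>0\}$, with $\kappa$ independent of $H$. If $Y$ were positive at the center of $Q$, then \eqref{nondeg} would give $S\ge\sup_QY\gtrsim c^4$. This is false for large $H$, so the bore is a gravity current.
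\end{proof}

\subsection{The shape of the front}

The right-hand side of \eqref{djl} degenerates on the bed, so Theorem~\ref{thm:caff} does not apply to $Y$ at the nose. We remove the degeneracy by adding two dimensions, a device used by Ni~\cite{ni} for vortex rings. Define
\[
 U(x,\xi):=\frac{Y(x,|\xi|)}{|\xi|}\qquad\text{for }x\in\R,\quad\xi\in\R^3,\quad|\xi|<H .
\]
This function is continuous, takes values in $[0,1]$, and equals $m(x)$ on the axis $\xi=0$. Off the axis,
\begin{equation}\label{lift}
 \Delta_{\R^4}U=\frac{\Delta Y}y=g\chi_{\{U>0\}},\qquad g:=\mu f(|\xi|U)(1-U).
\end{equation}
The axis has codimension three, so it is removable for bounded solutions. Thus \eqref{lift} holds in the whole cylinder and $U\in C^{1,\alpha}_\loc$. The function $g$ is then locally Lipschitz, and it equals $g_0:=\mu f(0)>0$ on $\{U=0\}$. Theorem~\ref{thm:caff} therefore applies at every free boundary point, including those on the axis. By rotational symmetry, each blowup limit is determined by its restriction to the meridian plane through the point, and the vector $e$ lies in that plane. We accordingly write $U=U(x,y)$.

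\begin{proof}[Proof of Theorem~\ref{thm:gc}\textup{(b)}]
The convex function $Y^*$ vanishes precisely on an interval $[0,h]$, and $0<h<H$. Let $I$ be the set of heights $y\ge0$ at which $U(\cdot,y)$ has a zero. Since $Y\ge Y^*$, we have $I\subset[0,h]$. As $x\to+\infty$, $U$ tends to zero uniformly on $\{|\xi|\le h\}$, so \eqref{nondeg} gives $[0,h)\subset I$. Moreover $U$ is nonincreasing in $x$ and tends to $1$ uniformly as $x\to-\infty$. Hence
\[
 \{U=0\}=\{x\ge\Xi(y),\ y\in I\}
\]
for a function $\Xi$ that is bounded below. Fix $y_0\in I$ and put $z_0=(x_0,y_0)$ with $x_0=\Xi(y_0)$. This is a free boundary point. Let $r$ denote the distance to $z_0$. By Theorem~\ref{thm:caff}, $U_x=O(r)$. Thus $w=-Y_x=-yU_x$ satisfies
\begin{equation}\label{wupper}
 w=O(r)\quad\text{if }y_0>0,\qquad w=O(r^2)\quad\text{if }y_0=0 .
\end{equation}

\emph{Step 1: alternative \textup{(ii)} does not occur.} A quadratic form that is monotone in $x$ on the whole space is independent of $x$. In case (ii), therefore, $U=B(y-y_0)^2+o(r^2)$ with $B>0$. We claim that $Y>0$ near $z_0$ on a closed sector of opening $\pi/\beta$, with its vertex $z_0$ removed, where
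\[
 \beta=3/2\quad\text{if }y_0=0,\qquad\beta=2/3\quad\text{if }y_0>0 .
\]
If $y_0=0$, take the sector with vertical axis; the claim follows from the expansion. If $y_0>0$, take the sector whose axis points upstream. The expansion gives positivity where $|y-y_0|\ge|x-x_0|$. Monotonicity in $x$ extends this to $x<x_0$ with $y\ne y_0$, and the definition of $\Xi(y_0)$ covers $x<x_0$ with $y=y_0$.

By Lemma~\ref{lem:stream}(a), $w>0$ and $\Delta w\le Cw$ in this sector. We use a barrier of the type in Oddson's lemma~\cite{oddson}. With $\theta$ the angle from the axis of the sector, let
\[
 v:=(r^\beta+r^{\beta+1/3})\cos\beta\theta .
\]
Then $\Delta v=\big((\beta+\frac13)^2-\beta^2\big)r^{\beta-5/3}\cos\beta\theta\ge Cv$ for small $r$. On a small truncated sector, the maximum principle gives $w\ge\varepsilon v$ for some $\varepsilon>0$. So $w\ge\varepsilon r^\beta$ on the axis of the sector. In both cases this contradicts \eqref{wupper}.

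\emph{Step 2: the normal is never vertical.} Alternative (i) therefore holds, and $e_1\le0$ by monotonicity in $x$. If $y_0=0$, rotational symmetry forces $e=(-1,0)$. Suppose that $y_0>0$ and $e_1=0$. The $C^1$ convergence of the blowups then gives $w=o(r)$. But $w$ is positive in the $C^{1,\alpha}$ domain $\{Y>0\}$ and vanishes at $z_0$, so this contradicts the Hopf lemma. Hence $e_1<0$ in all cases.

\emph{Step 3: conclusion.} Near $z_0$ the free boundary is thus a $C^1$ graph over the $y$-axis, with $\{U=0\}$ on its downstream side. By monotonicity in $x$, it is the graph of $\Xi$. It follows that $I$ is relatively open in $[0,H)$ and that $\Xi\in C^1(I)$. Consequently $I=[0,h)$. Since $\{U=0\}$ is closed and $h\notin I$, we have $\Xi(y)\to\infty$ as $y\nearrow h$. At $y_0=0$ the normal is horizontal, so $\Xi'(0)=0$. There $U=\frac12g_0(x_0-x)_+^2+o(r^2)$, and multiplying by $y$ gives \eqref{nose}.
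\end{proof}

\end{document}
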